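# S-duality of the full 𝒩=4 superconformal index

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the superconformal indices of 𝒩=4 super Yang–Mills theory with gauge groups SO(2n+1) and Sp(2n) coincide for every n and all values of the four fugacities. This identity between elliptic hypergeometric integrals was conjectured in 2009. We deduce it from a new constant term identity for affine root systems, which we prove by Bethe ansatz.

## 1. Introduction

Elliptic hypergeometric integrals were introduced by Spiridonov; see his thesis [1]. They were later recognized as superconformal indices, so dualities of gauge theories predict identities between them. We prove the identity predicted by Montonen–Olive duality.

Put $\theta(x)=(x;p)_\infty(p/x;p)_\infty$ and $\Gamma(x)=\prod_{j,k\ge0}\frac{1-p^{j+1}q^{k+1}/x}{1-p^jq^kx}$. Let $p,q,t,u,v$ lie in the punctured unit disc, with $tuv=pq$. For a reduced root system $R$ of rank $n$ with Weyl group $W_R$, the 𝒩=4 index is
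$$I_R=\frac{\big((p;p)_\infty(q;q)_\infty\Gamma(t)\Gamma(u)\Gamma(v)\big)^n}{|W_R|}\int_{\mathbb T^n}\prod_{\alpha\in R}\frac{\Gamma(tx^\alpha)\Gamma(ux^\alpha)\Gamma(vx^\alpha)}{\Gamma(x^\alpha)}\prod_j\frac{dx_j}{2\pi ix_j}.$$

**Theorem 1.** *$I_{B_n}=I_{C_n}$ for every $n$.*

Every other irreducible root system is isomorphic to its dual, so $I_R=I_{R^\vee}$ for all $R$.

**Previous results.**

- Gadde, Pomoni, Rastelli and Razamat [2, Appendix A] conjectured Theorem 1 and compared series expansions. For $n\le2$ it is a change of variables.
- Spiridonov and Vartanov [3] proved several limits, including the case $p=u=v=0$ for all $n$.
- Ren and Huang [4] tested the limit $p=v=0$ in low rank and by expansions.
- The strongest earlier result is due to Huang, Ren and Wang [5]. They proved the two-parameter flavored Schur case $t=q$ for all $n$, extending an unflavored result that they credit to Kulanthaivelu.

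To our knowledge, the four-parameter identity was open for every $n\ge3$. The index is the Euler characteristic of a classical supercharge cohomology, but these cohomologies differ for $B_3$ and $C_3$ (see [6]). So the theorem does not come from an isomorphism between them.

**Two intermediate results.** We use plethystic notation. Thus $\operatorname{PE}[f]=\exp\sum_{k\ge1}f_k/k$, where $f_k$ is $f$ with all variables and parameters raised to the power $k$. CT denotes the constant term. Put
$$K=\frac{(1-t)(1-u)(1-q/tu)}{1-q},\qquad \psi(x)=\operatorname{PE}[-Kx],\qquad \Psi_R=\prod_{\alpha>0}\psi(x^\alpha)\prod_{k\ge1}\prod_{\alpha\in R}\psi(p^kx^\alpha).$$

**Theorem 2.** *$\operatorname{CT}_x\Psi_{B_n}=\operatorname{CT}_x\Psi_{C_n}$ as formal power series in $p$.*

Give the ring of symmetric functions in an alphabet $X$ the scalar product with reproducing kernel $\operatorname{PE}[-KXY]$. Multiplication by $\operatorname{PE}[-KXU]$ is then adjoint to the substitution $X\mapsto X+U$. Hence the degree-preserving operator
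$$\mathsf Hg[X]=\operatorname{CT}_\xi\ \operatorname{PE}[-KX/\xi]\,g[X+\xi]$$
is self-adjoint. Set $\chi_B=e_2+e_1$, $\chi_C=h_2$, $\chi_D=e_2$. Let $G_R=\operatorname{PE}[-K\chi_R]$, and write $G_R^{(d)}$ for its component of degree $d$.

**Theorem 3.** *For all $d,n\ge0$,*
$$\langle G_C^{(d)},\mathsf H^nG_C^{(d)}\rangle=\langle G_D^{(d)},\mathsf H^nG_B^{(d)}\rangle .$$

Sections 2 and 3 derive Theorems 2 and 1 from Theorem 3. Sections 4–6 prove Theorem 3. We show that, in even degree, the components of $G_D,G_C,G_B$ along each eigenvector of $\mathsf H$ form a geometric progression.

**Sources of ideas.** The operator $\mathsf H$ is an integral of motion of Feigin, Kojima, Shiraishi and Watanabe [7]. The shuffle bimodule and its Bethe ansatz are due to Feigin, Jimbo, Miwa and Mukhin [8], building on work of Feigin–Odesskii, Neguț and [9]. We reprove what we need from them. The geometric progression was suggested by the M-theory description of an O3-plane as four orbifold points [10]. Sections 5–6 are an elementary version of Jeffrey–Kirwan residue and Harder–Narasimhan arguments for parabolic bundles on $\mathbb P^1$. Section 3 uses Spiridonov's notion of total ellipticity [1] and truncated Macdonald weights, as in work of van Diejen and Emsiz.

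Apart from textbook facts, the proof quotes only statements (M1) and (M2) of Section 3.

## 2. Theorem 3 implies Theorem 2

Let $s^2=p$, and let $(R,R')$ be $(C,C)$ or $(B,D)$. Define
$$Z(U,U')=\langle G_{R'}[s(X+U')],\,G_R[X+U]\rangle .$$
Since $\chi_R[X+U]=\chi_R[X]+XU+\chi_R[U]$, adjointness gives
$$Z(U,U')=G_R[U]\,Z(0,U+U'),\qquad Z(0,U)=G_{R'}[sU]\,Z(pU,0).\tag{2.1}$$
Now take $U=x_1+\dots+x_n$ and $\bar U=\sum x_i^{-1}$. Iterating the definition of $\mathsf H$ gives
$$\langle G_{R'}[sX],\mathsf H^nG_R\rangle=\operatorname{CT}_x\prod_{i<j}\psi(x_i/x_j)\;Z(U,\bar U).$$
Iterating (2.1) gives
$$Z(U,\bar U)=Z(0,0)\,G_R[U]\prod_{k\ge1}G_{R'}[s^{2k-1}(U+\bar U)]\;G_R[s^{2k}(U+\bar U)].$$
The adjoint characters of $C_n$ and $B_n$ are $h_2[U+\bar U]$ and $(e_2+e_1)[U+\bar U]$. So in both cases
$$\langle G_{R'}[sX],\mathsf H^nG_R\rangle=Z(0,0)\prod_{k\ge1}\psi(p^k)^n\cdot\operatorname{CT}\Psi_{R_n}.$$
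By Theorem 3, the left side is the same in the two cases. The case $n=0$ shows that $Z(0,0)=1+O(s)$ is also the same. Theorem 2 follows. ∎

## 3. Theorem 2 implies Theorem 1

Let $R$ be $B_n$ or $C_n$. These systems have the same number of roots of each height. Let $\alpha_0,\dots,\alpha_n$ be the simple roots of the untwisted affine system. Write $\delta=\sum m_i\alpha_i$ and $x^\delta=p$. In both cases $h:=\sum m_i=2n$.

Let $\mathcal P_l$ be the set of coweights $\lambda$ such that $j_i=\langle\lambda,\alpha_i\rangle\ge0$ for $i\ge1$ and $j_0=l-\sum_{i\ge1}m_ij_i\ge0$. Define $x_\lambda$ by $x_\lambda^\alpha=t^{\operatorname{ht}\alpha}q^{\langle\lambda,\alpha\rangle}$. Put
$$\varrho(y)=\frac{\theta(qy)\theta(ty)\theta(uy)\theta(qy/tu)}{\theta(y)\theta(qy/t)\theta(qy/u)\theta(tuy)},\qquad \mathsf w_\lambda=\prod_{\alpha>0}\ \prod_{i=0}^{\langle\lambda,\alpha\rangle-1}\varrho(t^{\operatorname{ht}\alpha}q^i).$$
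The function $\varrho$ is totally elliptic: it is unchanged when any one of $y,t,q$ is multiplied by $p$. Also $\varrho(y)\varrho(1/qy)=1$.

**Proposition 4.** *Let $l\equiv1\pmod h$ and $(t,q)=(\xi^{-l},\xi^h)$. Then $\sum_{\lambda\in\mathcal P_l}\mathsf w_\lambda$ is the same meromorphic function of $(\xi,u,p)$ for $B_n$ and $C_n$.*

*Proof.* First take generic $q,u$ in the unit disc. Substitute $t=1/\tau$ and $x^{\alpha_i}=\tau y_i$. An affine root $\beta$ contributes
$$\operatorname{PE}\Big[\frac{1-u}{1-q}(1-\tau)(1-q\tau/u)\,\tau^{\operatorname{ht}\beta-1}y^\beta\Big].$$
Therefore
$$\Psi_R=\prod_{i=0}^n\frac{(uy_i;q)_\infty}{(y_i;q)_\infty}\sum_{N\ge0}\tau^N\Phi_N(y),$$
with polynomials $\Phi_N$ and $\Phi_0=1$. By the $q$-binomial theorem, the coefficient of $y^m$ in $(uy;q)_\infty/(y;q)_\infty$ is
$$\frac{(u;q)_m}{(q;q)_m}=\sum_{j\ge0}r_jq^{jm},\qquad r_j=\lim_{y\to q^{-j}}(1-q^jy)\frac{(uy;q)_\infty}{(y;q)_\infty}.$$
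So for fixed $N$ and all large $d$, the coefficient of $\tau^Ny^{d\delta}$ in $\Psi_R$ is
$$\sum_{l\ge0}q^{dl}\sum_{\lambda\in\mathcal P_l}\Phi_N(q^{-j_0},\dots,q^{-j_n})\prod_ir_{j_i}.$$
This is a convergent power series in $q^d$. By Theorem 2, its coefficients agree for $B_n$ and $C_n$.

Sum over $N$, with $\tau$ small. We find that $\sum_{\lambda\in\mathcal P_l}\mathsf r_\lambda$ agrees for the two systems. Here $\mathsf r_\lambda$ is the value of $\prod_i(1-q^{j_i}y_i)\Psi_R$ at $x=x_\lambda^{-1}$, $p=t^{-h}q^{-l}$.

The factor $\psi(y)\prod_{k\ge1}\psi(p^ky)\psi(p^k/y)$ is multiplied by $\varrho(y)$ under $y\mapsto qy$. Hence $\mathsf r_\lambda=\mathsf r_0\mathsf w_\lambda$. The number $\mathsf r_0=r_0^nr_l(1+O(\tau))$ is nonzero and depends only on the heights of the roots.

Thus the two sums $\sum\mathsf w_\lambda$ agree on an open part of the locus $pt^hq^l=1$. This locus is parametrized by $(t,q)=(\xi^{-l}p^{(l-1)/h},\,\xi^hp^{-1})$, so they agree on all of it. Total ellipticity removes the powers of $p$. ∎

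Now write the integrand of $I_R$ as $\mu\,\Omega$, where $\mu=\prod_{\alpha\in R}(x^\alpha;q)_\infty/(tx^\alpha;q)_\infty$ and
$$\Omega=\operatorname{PE}\Big[\frac{1-t}{1-q}\Big(1-\frac{(1-u)(1-v)}{1-tuv/q}\Big)\sum_{\alpha\in R}x^\alpha\Big].$$
This is a power series in $u,v$ whose coefficients are $W_R$-invariant Laurent polynomials over $\mathbb Q(q,t)$. We use two known facts.

**(M1)** [11; 3, (14)] For both $B_n$ and $C_n$,
$$\int\mu=2^nn!\prod_{i=1}^n\frac{(t;q)_\infty(qt^{2i-1};q)_\infty}{(q;q)_\infty(t^{2i};q)_\infty}.$$

**(M2)** [12, §5] Let $\varpi$ be the minuscule coweight, $\rho$ the half-sum of positive roots, and $A_\nu=\prod_{\langle\alpha,\nu\rangle=1}\frac{1-tx^\alpha}{1-x^\alpha}$. The operator
$$\mathcal Df=\sum_{\nu\in W_R\varpi}A_\nu(x)\big(f(q^\nu x)-f(x)\big)$$
preserves invariant Laurent polynomials and satisfies $\int\mu\,\mathcal Df=0$. It is triangular on orbit sums. Its diagonal entry at a dominant $\kappa$ is $\sum_\nu t^{\langle\rho,\varpi+\nu\rangle}(q^{\langle\kappa,\nu\rangle}-1)$, which is nonzero for $\kappa\neq0$.

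By (M2), every invariant $f$ can be written over $\mathbb Q(q,t)$ as $f=\langle f\rangle+\mathcal Dg$, where $\langle f\rangle=\int\mu f/\int\mu$.

Define $\mathsf w^0_\lambda$ like $\mathsf w_\lambda$, using $\varrho_0(y)=\frac{(1-qy)(1-ty)}{t(1-y)(1-qy/t)}$ in place of $\varrho$. The relation $\Gamma(qx)=\theta(x)\Gamma(x)$ gives
$$\mathsf w_\lambda=\mathsf w_\lambda^0\,\Omega(x_\lambda)/\Omega(x_0).$$
On the curve $(t,q)=(\xi^{-l},\xi^h)$ we have $A_\nu(x_\lambda)=0$ whenever $\lambda+\nu\notin\mathcal P_l$. Otherwise $\mathsf w^0_\lambda A_\nu(x_\lambda)=\mathsf w^0_{\lambda+\nu}A_{-\nu}(x_{\lambda+\nu})$. Hence $\sum_\lambda\mathsf w_\lambda^0\,\mathcal Dg(x_\lambda)=0$.

Fix an order in $u,v$. Only finitely many denominators occur up to that order. So for all large $l\equiv1\pmod h$, we have on the curve, to that order,
$$\Omega(x_0)\sum_{\lambda\in\mathcal P_l}\mathsf w_\lambda=\langle\Omega\rangle\sum_{\lambda\in\mathcal P_l}\mathsf w^0_\lambda .$$
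The left side is the same for $B_n$ and $C_n$, by Proposition 4 and the equality of heights. So is its constant term $\sum\mathsf w^0_\lambda$. This constant term is nonzero, because all its summands are positive at the point $t=q=e^{2\pi i/(h+l)}$ of the curve.

Each coefficient of $\langle\Omega\rangle_{B_n}-\langle\Omega\rangle_{C_n}$ is therefore a rational function of $(q,t)$ vanishing on infinitely many curves. It is zero. By (M1), Theorem 1 holds for small $u,v$, and hence everywhere by analytic continuation. ∎

## 4. Bethe vectors

It remains to prove Theorem 3. Both sides vanish for odd $d$, so fix an even $d\ge2$. Choose algebraically independent real numbers with $0<b<1$ and $0<a<b^d$. Put $c=1/ab$, and let $q$ be a formal variable. It suffices to treat $(t,u)=(a,c)$, for which
$$K=\frac{(1-a)(1-c)(1-bq)}{1-q}.$$
The letter $e$ will range over $\{a,b,c\}$.

### 4.1. The shuffle product

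Let
$$\omega(x,y)=\frac{\prod_e(x-ey)}{(x-y)^3},\qquad \phi(x)=\frac{x-b}{x-1}.$$
For symmetric rational functions $F,G$, define
$$F*G=\sum_{I\sqcup J}F(x_I)G(x_J)\prod_{i\in I,\,j\in J}\omega(x_j,x_i).$$
We also use a second copy of the space of functions, called *marked*. A product with one marked factor is marked. If $G$ is marked, the summand has the extra factor $\phi_I=\prod_{i\in I}\phi(x_i)$. These products are associative. Let $\mathsf o$ be the marked constant $1$ in no variables.

Call $x=(x_1,\dots,x_d)$ *regular* if $x_i\notin\{0,1,b\}$ and $x_i/x_j\notin\{1,a,b,c\}$ for $i\ne j$. A *Bethe point* is a regular solution of
$$q\mathcal B_i=1\quad(1\le i\le d),\qquad \mathcal B_i=\phi(x_i)\prod_{j\ne i}\frac{\omega(x_j,x_i)}{\omega(x_i,x_j)}=\phi(x_i)\prod_{j\neq i}\prod_e\frac{ex_i-x_j}{x_i-ex_j}.$$
At a Bethe point, for marked $G$ and for $F$ in $k$ variables,
$$(G*F)(x)=q^k(F*G)(x).\tag{4.1}$$
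Put
$$E_k=\prod_{1\le i<j\le k}\frac{(x_i-cx_j)(x_i-x_j/c)}{(x_i-x_j)^2},\qquad E(w)=\sum_{k\ge0} w^kE_k.$$

**Lemma 5.** *The $E_k$ commute, so $E[w_1+\dots+w_r]=E(w_1)*\cdots*E(w_r)$ defines $E[W]$ for any alphabet $W$. For a Bethe point $x$, the symmetric function*
$$g_x[X]=\big(E[-(1-a)(1-bq)X]*\mathsf o\big)(x)$$
*is an eigenvector of $\mathsf H$ with eigenvalue $1-(1-a)(1-c)\sum x_i$.*

*Proof.* Let $S(y)=\frac{(1-ay)(1-by)}{(1-y)(1-aby)}$, $S_{IJ}=\prod_{I\times J}S(x_i/x_j)$ and $\Sigma_I=\sum_Ix_i$. We claim that in any number $k$ of variables,
$$\sum_{I\sqcup J}S_{IJ}\big(w^{|I|}z^{|J|}-z^{|I|}w^{|J|}\big)=0,\tag{4.2}$$
$$\sum_{I\sqcup J}S_{IJ}\,\phi_I\Big((ab)^{|J|}\big[(1-a)(\Sigma_I-c\Sigma_J)-1\big]+a^{|I|}b^{|J|}\Big)=0.\tag{4.3}$$
The first is an identity of Ruijsenaars. Both follow by induction on $k$ and Liouville's theorem in $x_1$:

- By symmetry there are no poles at $x_i=x_j$.
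- Since $S(1/aby)=S(y)$, the residue at $x_j=abx_i$ is a multiple of the same sum in the other $k-2$ variables.
- Since $\phi(x)/S(1/x)=\phi(x/a)$, the residue of (4.3) at $x_1=1$ is a multiple of (4.3) in $x_2/a,\dots,x_k/a$.
- Both sums are bounded as $x_1\to\infty$. At $x_1=0$ they equal $w+z$ and $b(1+a)$, respectively, times the sum in $k-1$ variables.

We now omit the symbol $*$. In degree $k$, we have $E(w)E(z)=E_k\sum S_{IJ}w^{|I|}z^{|J|}$. So (4.2) gives commutativity.

Let $\partial$ be multiplication by $\sum x_i$, which is a derivation. The two expressions
$$\partial E(w)\,E(z)+E(w)\,\partial E(z),\qquad z\,\partial E(w)\,E(z)+cw\,E(w)\,\partial E(z)$$
are symmetric in $w,z$. For the second, apply (4.2) with an extra variable $y$ and take the coefficient of $1/y$ at infinity. With $L(w)=E(w)^{-1}\partial E(w)=\sum_{k\ge1} L_kw^k$, these two symmetries give
$$(w-z)E(z)^{-1}L(w)E(z)=(w-cz)L(w)-(1-c)wL(z).\tag{4.4}$$
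Equivalently, $E(z)^{-1}L_iE(z)=\sum_{j\ge0}h_j[(1-c)z]L_{i+j}$. Induction on the number of letters of $W$ yields
$$E[-W]\,\partial E[W]=\frac1{1-c}\sum_{k\ge1}h_k[(1-c)W]\,L_k.\tag{4.5}$$
At $z=abw$, (4.4) says that $L(w)=c\,\partial E(abw)\,E(abw)^{-1}$. Hence (4.3) becomes
$$(1-a)\big(L(\xi)\,\mathsf o-\mathsf o\,L(\xi)\big)=\mathsf o-E[-(1-a)\xi]\;\mathsf o\;E[b(1-a)\xi].$$
Combining this with (4.5), we get
$$\begin{aligned}&\big(1-(1-a)(1-c)\partial\big)\big(E[W]\,\mathsf o\,E[-W]\big)\\&\qquad=\operatorname{CT}_\xi\operatorname{PE}[(1-c)W/\xi]\;E[W-(1-a)\xi]\;\mathsf o\;E[-W+b(1-a)\xi].\end{aligned}$$
At a Bethe point, (4.1) replaces $E[W_1]\,\mathsf o\,E[W_2]$ by $E[W_1+qW_2]\,\mathsf o$. Finally, substitute $(1-q)W=-(1-a)(1-bq)X$. ∎

### 4.2. Existence of Bethe points

Identify the box $(i,j)\in\mathbb Z_{\ge0}^2$ with the number $a^ic^j$.

**Lemma 6.** *For some $N$, each partition $\lambda$ of $d$ has a Bethe point $x^\lambda$ over $\mathbb R[[q^{1/N}]]$ whose coordinates at $q=0$ are the boxes of $\lambda$.*

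*Proof.* We use the variational method of Yang and Yang. For $s\in\lambda$, write $x_s=s\exp\delta_s$. Consider the compact set on which the $\delta_s$ are nonnegative, weakly increase along rows and columns, and have sum at most a small $\epsilon$.

Each pair factor of $\mathcal B_s$ is inverted when its two variables are exchanged, and logarithmic singularities are integrable. So there is a continuous function $\mathcal Y$ with $\partial\mathcal Y/\partial\delta_s=\log|\mathcal B_s|$. Maximize $\mathcal Y+\log q\sum\delta_s$ for real $q>0$. The maximum points tend to $0$ as $q\to0$.

Suppose that, at a maximum, some box has the same value $\delta_s$ as an adjacent predecessor, or the corner box has value $0$. Take a maximal such box $s$, and increase $\delta_s$ slightly. Each such equality gives a pole of $\mathcal B_s$ at the starting point. A zero can come only from equality with the diagonal predecessor $bs$, and in that case there are two poles. So $\log|q\mathcal B_s|>0$ along the perturbation, contradicting maximality.

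Thus the maximum is interior. It is a regular point with $q|\mathcal B_s|=1$ for all $s$.

It remains to check signs. With $y=x_s/x_{s'}$, the pair factor is
$$\frac{(y-bc)(y-ab)(y-1/b)}{(y-c)(y-a)(y-b)}.$$
It is negative only on $(bc,c)\cup(ab,a)\cup(b,1/b)$. Since $a<b^d$, a ratio of distinct boxes meets the closure of this set only at endpoints. At each endpoint, strict monotonicity of $\delta$ moves $y$ outside. Likewise $x_s\notin(b,1)$, so $\phi(x_s)>0$. Hence $q\mathcal B_s=1$.

The semialgebraic curve selection lemma now gives a Puiseux series solution. ∎

The eigenvalues of the vectors $g_\lambda:=g_{x^\lambda}$ are distinct at $q=0$. Hence the $g_\lambda$ are pairwise orthogonal.

### 4.3. Traces

A *letter* is a Laurent polynomial in one variable. A *word of degree $k$* is a sequence of $k$ letters and one symbol $\mathsf o$, regarded as multilinear in the letters. Symmetric Laurent polynomials act on the span of words by multiplication, compatibly with taking shuffle products.

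Each $E_k$ is a linear combination of shuffle products of letters. To see this, consider the symmetrizations of
$$f\prod_{i<j}\frac{(x_j-ax_i)(x_j-bx_i)}{x_j-x_i},$$
where $f$ is a Laurent polynomial. They form an ideal in the ring of symmetric Laurent polynomials. At any point, the numerator is nonzero once the coordinates are ordered by increasing modulus. Symmetrization of $f/\prod(x_j-x_i)$ is surjective, also after completion at that ordering. So the ideal has no zeros and contains $1$. If $f_0$ gives $1$, then
$$E_k=\operatorname{Sym}\Big(f_0\prod_{i<j}(x_j-x_i/c)\,\omega(x_j,x_i)\Big).\tag{4.6}$$
This formula holds for arbitrary $c$.

A *short relation* is a linear combination of sequences of length at most three, with or without $\mathsf o$, whose shuffle product is zero. A *trace* is an $\mathbb R$-linear map $\ell$ from the span of words of degree $d$ to $\mathbb R((q^{1/N}))$ such that:

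- **(T1)** the $q$-orders of its values are bounded below;
- **(T2)** it kills short relations inserted anywhere in a word;
- **(T3)** $\ell(wf)=q\,\ell(fw)$ for each letter $f$ and each word $w$ of degree $d-1$.

Evaluating the shuffle product at $x^\lambda$ gives a trace $\operatorname{ev}_\lambda$.

**Lemma 7.** *The $\operatorname{ev}_\lambda$ form a basis of the space of traces.*

*Proof.* They are nonzero on $E_d*\mathsf o$ and have distinct eigenvalues for $\sum x_i$. So they are independent.

Let $\mathcal M=\bigoplus\mathcal M_k$ be the span of all words, modulo inserted short relations and words not ending in $\mathsf o$. The coefficient of the lowest power of $q$ in a nonzero trace is a nonzero functional on $\mathcal M_d$. It therefore suffices to span $\mathcal M$ by vectors $|\lambda\rangle$ indexed by partitions.

Write $\eta[x,y]$ for the combination of two-letter sequences obtained by expanding a Laurent polynomial $\eta$ and putting the power of $x$ first. Use the same notation for three entries. Let $\kappa(x,y)=\prod_e(x-ey)$. We have the following short relations.

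- **(R1)** $(x-1)f(x)\,\mathsf o=\mathsf o\,(x-b)f(x)$.
- **(R2)** $\eta\,\kappa(x,y)[x,y]+\eta\,\kappa(y,x)[y,x]=0$ for every $\eta$.
- **(R3)** Given a point with $x=ey$, $y=e'z$ and $e\ne e'$, there are $\eta_1,\eta_2,\eta_3$, all nonzero at that point, such that $\eta\eta_1[x,y,z]+\eta\eta_2[y,z,x]+\eta\eta_3[z,x,y]=0$ for every $\eta$. The same holds with $\mathsf o$ in place of $z$, at $(x,y)=(b,1)$.

To prove (R3), note that the three shuffle kernels each have exactly one linear factor vanishing at the point. These factors are $x-ey$, $y-e'z$ and $z-x/ee'$, which are linearly dependent. Clear the other factors. With $\mathsf o$, first multiply by $(x-1)(y-1)$; the factors are then $x-b$, $x-by$ and $y-1$.

We construct the $|\lambda\rangle$ inductively so that
$$f|\mu\rangle=\sum_{y\in\operatorname{Add}(\mu)}f(y)\,m_{\mu y}\,|\mu+y\rangle,\qquad m_{\mu y}\ne0,$$
where $\operatorname{Add}(\mu)$ is the set of addable boxes. Relation (R1) starts the induction.

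Let $y$ be a removable box of $\lambda$. Apply (R2) to $|\lambda-y\rangle$, with $\eta$ selecting the box $y$ and vanishing for $x\in\operatorname{Add}(\lambda-y)$. This shows that $f|\lambda\rangle=\sum_xf(x)|\lambda;x\rangle$ for some vectors $|\lambda;x\rangle$, where $x$ runs over the distinct points
$$\{ay,by,cy\}\sqcup\operatorname{Add}(\lambda-y).$$
Relation (R2) at the point $(y,y)$ gives $|\lambda;y\rangle=0$. We must still exclude a non-addable $x=ey$. There are three cases.

1. Suppose $\lambda$ has another removable box $y'$. Then $|\lambda;x\rangle\ne0$ requires $ey=e'y'$ for some $e'$. As $y,y'$ are incomparable, $\{e,e'\}=\{a,c\}$. But then $x$ is addable.
2. Suppose $\lambda$ is a rectangle with more than one box. Then $y$ has an adjacent predecessor $z=y/e'$ with $e'\ne e$. Neither $x$ nor $y$ is addable to $\lambda-y-z$. So (R3) applied to $|\lambda-y-z\rangle$ gives $|\lambda;x\rangle=0$.
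3. Suppose $\lambda$ is one box. Then $x=b$, and (R3) with $\mathsf o$ applies.

Finally, (R2) shows that all vectors $|\lambda;x\rangle$ with the same $\lambda+x$ are proportional, with nonzero constants. This completes the induction. ∎

## 5. Three traces in geometric progression

### 5.1. Definition

Keep $a,b$ fixed, but let $c,\alpha,\beta$ be independent variables in the punctured unit disc. Put
$$P(x)=1-\alpha/x,\qquad Q(x)=1-1/(\beta x),\qquad \phi=Q/P,$$
$$V_\zeta(x,y)=(1-\zeta x/y)(1-\zeta y/x).$$
Section 4 corresponds to the *special point* $(c,\alpha,\beta)=(1/ab,1,1/b)$, which we will reach by rational continuation.

Call a symmetric function *admissible* if it is a Laurent polynomial in $x,c,\alpha,\beta$ divided by $\prod_{i<j}(x_i-x_j)^2$ and, if marked, by $\prod P(x_i)$. Shuffle products preserve admissibility.

Put $x_0=1$. We call a pole at $x_i=ex_j$ an *arrow* $j\to i$ of weight $e$. Poles at $P(x_i)=0$ and $Q(x_i)=0$ are arrows $0\to i$ and $i\to0$, of weights $\alpha$ and $\beta$. For a rational function $g$ whose only poles on $(\mathbb C^*)^d$ are arrows, define
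$$\operatorname{Res}g=\sum_{\pi}(-1)^m\operatorname{CT}_\pi g.$$
Here $\pi=(\pi_0,\dots,\pi_m)$ runs over ordered set partitions of $\{0,\dots,d\}$ with $0\in\pi_0$. The symbol $\operatorname{CT}_\pi$ denotes the mean over the torus $|x_i|=\epsilon^j$ $(i\in\pi_j)$, for small $\epsilon$.

**Lemma 8.** *If no arrow enters some nonempty $U\subset\{1,\dots,d\}$ from outside, then $\operatorname{Res}g=0$.*

*Proof.* Let $\pi_j$ be the first block meeting $U$. If $\pi_j\subset U$, merge it with $\pi_{j-1}$. Otherwise split it into $(\pi_j\setminus U,\ \pi_j\cap U)$. This involution reverses the sign, and the change of contour crosses no pole. ∎

For $\gamma\in\{0,1\}$, define
$$\varphi_\gamma=\sum_{\substack{I\sqcup J\\|I|=|J|=d/2}}f_\gamma(I)\prod_{i<j}V_1(x_i,x_j)^{\pm1}\prod_{i\in I,\,j\in J}\omega(x_i,x_j)^{-1}.$$
The exponent is $+1$ when $i,j$ lie in the same part and $-1$ otherwise, and
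$$f_0(I)=\prod_{i\in I}Q(x_i),\qquad f_1(I)=\prod_{i\in I}x_i^{-1}\prod_{j\in J}x_jP(x_j).$$
Each $\varphi_\gamma$ is symmetric and vanishes on the diagonals, hence vanishes there to second order. For admissible marked $F$ in $d$ variables, put
$$\ell_{\gamma\gamma'}(F)=\sum_{k\in\mathbb Z^d}\operatorname{Res}\Big(\varphi_\gamma\varphi_{\gamma'}F\prod_i\frac{(q\mathcal B_i)^{k_i}}{Q(x_i)}\Big),$$
$$\ell_*(F)=\sum_{k\in\mathbb Z^d}\operatorname{Res}\Big(F\prod_{i<j}V_1(x_i,x_j)^2\prod_iP(x_i)(q\mathcal B_i)^{k_i}\Big).$$

Set $k_0=0$. An arrow $j\to i$ has order at most $k_i-k_j$ plus a constant independent of $F$. If some $k_i$ is very negative, the variables below a large gap in the values $k_0,\dots,k_d$ receive no arrows. By Lemma 8, we may therefore restrict to $k_i\ge-C$, with $C$ independent of $F$. This gives (T1).

For marked $G$ and a letter $f$, the difference $G*f-q\,f*G$ is a sum of terms, each carrying a factor $1-q\mathcal B_i$. Summation over $k_i$ telescopes, which gives (T3).

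### 5.2. Ordering contours by slope

Let $F=F_r*\cdots*F_0$ have admissible factors, with $F_{s_0}$ marked. Expand $F$, $\varphi_\gamma$ and $\varphi_{\gamma'}$. Each variable acquires a *type* $(k_i,\sigma_i,\sigma_i',s_i)$. Here $\sigma_i,\sigma'_i\in\{0,1\}$ record membership in the two sets $I$, and the *level* $s_i$ records the factor of $F$. Give the vertex $0$ the type $(0,\gamma,\gamma',s_0)$. Put
$$\varepsilon_i=(2\sigma_i-1,\,2\sigma_i'-1),\quad \nu_i=2k_i+\sigma_i+\sigma_i',\quad m_{ij}=[\sigma_i\ne\sigma_j]+[\sigma_i'\ne\sigma_j'],\quad\boldsymbol\gamma=(\gamma,\gamma').$$
Then $\sum_{i\ge1}\varepsilon_i=0$, and the corresponding term of the integrand of $\ell_{\gamma\gamma'}(F)$ is
$$\prod_i\frac{q^{k_i}x_i^{-\boldsymbol\gamma\cdot\varepsilon_i}}{P(x_i)^{n_{0i}}Q(x_i)^{n_{i0}}}\ \prod_{i<j}V_1(x_i,x_j)^{\varepsilon_i\cdot\varepsilon_j}\ \prod_{i\ne j}\omega(x_i,x_j)^{-n_{ji}}\ \prod_s\hat F_s.\tag{5.1}$$
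Here $\hat F_s$ is $F_s$ with its denominator $\prod P$ removed, and
$$n_{ji}=\tfrac12(\nu_i-\nu_j+m_{ij})-[s_i<s_j]\in\mathbb Z.\tag{5.2}$$
If $i$ or $j$ is $0$, replace $m_{ij}$ by $2-m_{ij}$ in (5.2).

Call variables $i,j$ with $s_i>s_j$ and $\varepsilon_i=-\varepsilon_j$ *contractible* if either

- $k_i=k_j$ and $\varepsilon_i=(-1,-1)$, or
- $k_i=k_j-1$ and $\varepsilon_i=(1,1)$.

To *contract* them, set $x_i=x_j$ and replace their mutual factor in (5.1) by $-1/\Pi$, where $\Pi=(1-a)(1-b)(1-c)$. The result is a *pair*. An uncontracted variable is a *single*.

A single, or the vertex $0$, has *degree* $\nu_i$ and *slope* $\nu_i+3^{s_i-r-1}$. The degree and slope of a pair are the averages of those of its members. Thus a pair has degree $k_i+k_j+1$. For given degree and two distinct levels, there is exactly one contractible configuration. The slope determines the degree and the level or levels.

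**Lemma 9.** *The value $\ell_{\gamma\gamma'}(F)$ is obtained as follows. Sum over $\pi$, with sign $(-1)^m$, over types, and over sets of disjoint contractions inside the blocks of $\pi$. Integrate over contours whose radii increase with slope inside each block.*

*In these integrands no arrow decreases slope. There are no diagonal poles between equal slopes. An arrow between equal slopes joins two singles with opposite $\varepsilon$, or the vertex $0$ and a single of its own type, or two pairs.*

*Proof.* The order of vanishing of (5.1) along $x_i=x_j$ is at least $2-m_{ij}-[s_i\ne s_j]$. So diagonal poles are simple, and require $\varepsilon_i=-\varepsilon_j$ and $s_i\ne s_j$. After a residue is taken, the merged variable has no further diagonal poles, because $m_{il}+m_{jl}=2$ for every $l$. By adjacent transpositions, changing the order of nearly equal radii therefore produces a sum of residues over sets of disjoint inverted pairs.

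The sum over the $\sigma_i,\sigma_i'$ has no diagonal poles. So we may start with radii ordered lexicographically by $(k_i,s_i)$, and then pass to the order by slope. The inverted pairs that can carry a pole are exactly the contractible ones. For $s_i>s_j$, the mutual factor near the diagonal is
$$\frac{(-1)^{(\nu_i-\nu_j)/2}}{\Pi}\,\frac{x_j}{x_i-x_j}.$$
In the first contractible case, $\nu_i=\nu_j-2$ and $x_i$ moves inward past $x_j$. In the second, $\nu_i=\nu_j$ and it moves outward. Both contribute $-1/\Pi$.

For singles and the vertex $0$, the assertions about arrows follow from (5.2). Now suppose one end is a pair. Let the source and target have $\rho,\rho'\in\{1,2\}$ members and degrees $\nu,\nu'$. Summing (5.2) bounds the order of the arrow by
$$\tfrac12\rho\rho'(\nu'-\nu+1)-\#\{(j,i):\ j\text{ in the source},\ i\text{ in the target},\ s_i<s_j\}.$$
If this is positive, then either $\nu'>\nu$, or $\nu'=\nu$ and the last count is less than $\rho\rho'/2$. In the latter case, both the minimum and the maximum level weakly increase from source to target. So the slope does not decrease. ∎

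**Proposition 10.** *On words, $\ell_{\gamma\gamma'}$ extends to the special point. There it has the form*
$$\ell_{\gamma\gamma'}=\sum_\lambda m_\lambda\,y_{\gamma\lambda}\,y_{\gamma'\lambda}\operatorname{ev}_\lambda,\tag{5.3}$$
*for some scalars $m_\lambda,y_{0\lambda},y_{1\lambda}$.*

*Proof.* Expand all denominators in Lemma 9 as geometric series on the contour. Each denominator gives an oriented edge. Edges between different radii point to the larger radius. The constant term is a sum over nonnegative integer flows with prescribed divergence. It is therefore a rational function whose denominators are powers of $\Pi$ and factors $1-(\text{weight of a simple cycle})$. Cycles occur only within one slope.

Suppose that all factors $F_s$ but one contain a single vertex, counting $0$, and that the remaining factor contains at most three. Then two pairs cannot have the same slope. By Lemma 9, the only simple cycles have length two. Their weights are $ee'$ or $\alpha\beta$, and none equals $1$ at the special point. So $\ell_{\gamma\gamma'}(F)$ is regular there.

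This applies to words. It also gives (T2), because the deformed shuffle product of a short relation is a combination of admissible functions with coefficients vanishing at the special point. Thus $\ell_{\gamma\gamma'}$ specializes to a trace. So does $\ell_*$, since its arrows strictly increase $k_i$ and form no cycles.

Let $A=\prod_{i\ne j}\prod_e(1-ex_j/x_i)$. Then $Y_\gamma=A\varphi_\gamma/\prod_{i<j}V_1(x_i,x_j)$ is a symmetric Laurent polynomial, and
$$\ell_{\gamma\gamma'}\Big(A^2\prod_iP(x_i)Q(x_i)\cdot F\Big)=\ell_*(Y_\gamma Y_{\gamma'}F).$$
Expand both traces by Lemma 7. The factor $A^2\prod PQ$ is nonzero at every $x^\lambda$, by regularity. So (5.3) holds with $y_{\gamma\lambda}=Y_\gamma(x^\lambda)$. ∎

## 6. Evaluation of the traces

### 6.1. Two auxiliary integrals

Let $\mathcal L=x_1\cdots x_m/(y_1\cdots y_n)$. With CT denoting the mean over the unit torus, define
$$J^{(j)}_{m,n}=\frac{(1-ab)^{m+n}}{m!\,n!}\operatorname{CT}\ \mathcal L^j\,\frac{\prod_{i<i'}V_1V_{ab}(x_i,x_{i'})\prod_{i<i'}V_1V_{ab}(y_i,y_{i'})}{\prod_{i,i'}V_aV_b(x_i,y_{i'})},$$
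$$J_m=\frac{\vartheta^m}{m!}\operatorname{CT}\prod_{i<i'}\frac{V_1V_{ab}}{V_aV_b}(x_i,x_{i'}),\qquad \vartheta=\frac{1-ab}{(1-a)(1-b)}.$$
Put
$$\Theta(T)=\sum_m J_mT^m,\qquad \Theta_j(T)=\sum_m J^{(j)}_{m,m}T^m=\Theta_{-j}(T),\qquad \Theta_{\rm odd}(T)=\sum_m J^{(0)}_{m+1,m}T^m.$$

**Lemma 11.** *We have $\Theta=\operatorname{PE}[\vartheta T]$, and $\Theta_j=\operatorname{PE}[\vartheta_jT]$ for $j=0,1$, where*
$$\vartheta_0=\frac{(1-ab)(1+ab)}{(1-a^2)(1-b^2)},\qquad \vartheta_1=\frac{(1-ab)(a+b)}{(1-a^2)(1-b^2)}.$$
*Moreover,*
$$\Theta_2(T)+\sqrt{T/ab}\ \Theta_{\rm odd}(T)=\frac{1+\sqrt{T/ab}}{1+\sqrt{abT}}\ \Theta_0(T).\tag{6.1}$$

*Proof.* Let $\mathcal R(\xi)=\prod(1-b\xi/y_i)/\prod(1-\xi/x_i)$. Partial fractions give
$$\sum_i\frac{\prod_{i'}(1-bx_i/y_{i'})}{\prod_{i'\ne i}(1-x_i/x_{i'})}=\begin{cases}1-b^m\mathcal L,&m=n,\\1,&m=n+1.\end{cases}$$
Insert this in the integral. In term $i$, move $\xi=x_i$ to infinity.

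The residues create strings $\xi,a\xi,\dots,a^{r-1}\xi$, alternately of $x$- and $y$-variables. The factors involving $\xi$ divided by a remaining variable telescope to $\mathcal R(a^r\xi)$ in the remaining variables, with $x,y$ exchanged for odd $r$. So the only outer poles extend the string. The other factors linking the string to the remaining variables tend to $1$. The internal factor of the string is
$$C_r=\frac{(ab;a^2)_{\lceil r/2\rceil}}{(a^2;a^2)_{\lfloor r/2\rfloor}}.$$
A string of length $2k$ contributes $a^{-k}$ to $\mathcal L$. One of length $2k+1$ contributes $a^k\xi$. By the $q$-binomial theorem,
$$\mathcal C(T)=\sum_k C_{2k}T^k=\operatorname{PE}\Big[\frac{1-ab}{1-a^2}T\Big],\qquad \mathcal C_{\rm odd}(T)=\sum_k C_{2k+1}T^k=\frac{1-ab}{1-abT}\,\mathcal C(T).$$
Collect the contributions at infinity for $m=n$ with $j=0,-1,1$, and for $m=n+1$ with $j=0$. This gives, in that order,
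$$\Theta_0(T)=\mathcal C(T)\Theta_1(bT),\qquad \Theta_1(T)=\mathcal C(aT)\Theta_0(bT),$$
$$\Theta_1(T)=\mathcal C(T/a)\Theta_2(bT)-\tfrac Ta\,\mathcal C_{\rm odd}(T/a)\Theta_{\rm odd}(bT),\qquad \Theta_{\rm odd}(T)=\mathcal C_{\rm odd}(T)\Theta_1(bT).$$
The first two equations determine $\Theta_0$ and $\Theta_1$. The last two give $\Theta_{\rm odd}=\frac{1-ab}{1-abT}\Theta_0$ and $\Theta_2=\frac{1-T}{1-abT}\Theta_0$, which imply (6.1).

For $J_m$, use the same partial fraction identity with $y=x$. The internal factor of a string is now $(ab;a)_r/(a;a)_r$. This yields $\Theta(T)=\operatorname{PE}\big[\frac{1-ab}{1-a}T\big]\Theta(bT)$, which determines $\Theta$. ∎

### 6.2. The traces reproduce $G_D$, $G_C$ and $G_B$

**Proposition 12.** *Let $R=D,C,B$ according as $\nu_0=\gamma+\gamma'$ is $0,1,2$. At the special point,*
$$\frac1{d!}\,\ell_{\gamma\gamma'}\big(E[-(1-a)(1-bq)X]*\mathsf o\big)=\Big(\frac{ab\,q^{(\nu_0-1)/2}}{1-ab}\Big)^dG_R^{(d)}[X].\tag{6.2}$$

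*Proof.* Take $F=E(w_r)*\cdots*E(w_1)*\mathsf o$, so that $s_0=0$. By (4.6), we may compute with deformed parameters and specialize afterwards.

Apply Lemma 9. A *group* consists of all singles or pairs of one slope in one block of $\pi$. Let all ratios between consecutive radii tend to infinity. By Lemma 9, no poles are crossed. Call a group *large* if it lies above the vertex $0$, and *small* otherwise. The large groups are those in $\pi_0$ of degree $\nu\ge\nu_0$.

*Step 1: the surviving terms.* Between different groups, the factors $\omega$ tend to $1$ or $abc$, and the factors of $E_k$ tend to $1$. Also $V_1(x,y)\sim-x/y$ for $|x|\gg|y|$, and its exponents in (5.1) are even. Up to constants, the one-variable factor in (5.1) behaves like $x_i^{-\boldsymbol\gamma\cdot\varepsilon_i}$ at infinity and like $x_i^{-(1,1)\cdot\varepsilon_i/2}$ at zero.

Consider a gap between consecutive radii, with ratio $\xi$. Let $U$ be the set of variables on the side not containing $0$, and put $\varepsilon_U=\sum_{i\in U}\varepsilon_i$. The integrand has order
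$$\xi^{-|\varepsilon_U|^2-\boldsymbol\gamma\cdot\varepsilon_U}\quad\text{if $U$ is large},\qquad \xi^{-|\varepsilon_U|^2+(1,1)\cdot\varepsilon_U/2}\quad\text{if $U$ is small}.$$
The two coordinates of $\varepsilon_U$ have the same parity. So the exponent is at most zero. It vanishes only if $\varepsilon_U=0$, or if $U$ is large and $\boldsymbol\gamma=(1,1)=-\varepsilon_U$.

Hence the limit exists. Only terms with all exponents zero survive, and each of them is a product of integrals over its groups.

*Step 2: the group integrals.* Within one group, the mutual factors are
$$\frac{V_1V_c}{c},\qquad\frac1{c\,V_aV_b},\qquad\frac{V_1V_c}{c^2V_aV_b}.$$
These are for two singles with equal $\varepsilon$, two singles with opposite $\varepsilon$, and two pairs, respectively. No poles in $x$ now depend on $c,\alpha,\beta$. So we may pass to the special point under the integral sign, where $V_c=c^2V_{ab}$.

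Since $\sum\varepsilon_i=0$, we have $\prod q^{k_i}=\prod q^{(\nu_i-1)/2}$. Put
$$\tilde w_s=\frac{\sqrt{ab}\;q^{(\nu_0-1)/2}}{1-ab}\,w_s .$$
Consider a large group of degree $\nu_0+N$. A group of $m$ pairs contributes $(q^N\tilde w_s\tilde w_{s'})^mJ_m$. A group with $m$ and $n$ singles of the two signs contributes
$$(ab)^{-(m-n)^2/2}\,(q^{N/2}\tilde w_s)^{m+n}J^{(j)}_{m,n}.$$
The exponent $j$ is read from the remaining monomial $\prod x_i^{-(\varepsilon_U+\varepsilon_{U'}+\boldsymbol\gamma)\cdot\varepsilon_i}$, where $U,U'$ belong to the two adjacent gaps. Singles of even degree have $\varepsilon=\pm(1,1)$. Those of odd degree have $\varepsilon=\pm(1,-1)$.

In a small group, the monomial is $\prod x_i^{-(1,1)\cdot\varepsilon_i/2}$ instead. By (5.2), the factors $P,Q$ also contribute $b^{N+1}$ for every two variables with opposite $\varepsilon$.

Write $T=q^N\tilde w_s\tilde w_{s'}$ for pairs and $T=q^N\tilde w_s^2$ for singles. Summing over the sizes of a group gives:

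| Group | Large | Small |
|---|---|---|
| pairs | $\Theta(T)$ | $\Theta(b^{N+1}T)$ |
| singles, $\nu_0=0$, $N$ even | $\Theta_0(T)$ | $\Theta_1(b^{N+1}T)$ |
| singles, $\nu_0=2$, $N$ even | (6.1) | $\Theta_1(b^{N+1}T)$ |
| singles, $\nu_0\in\{0,2\}$, $N$ odd | $\Theta_0(T)$ | $\Theta_0(b^{N+1}T)$ |
| singles, $\nu_0=1$, $N$ even | $\Theta_1(T)$ | $\Theta_0(b^{N+1}T)$ |
| singles, $\nu_0=1$, $N$ odd | $\Theta_1(T)$ | $\Theta_1(b^{N+1}T)$ |

In the third row, a large group either preserves $\varepsilon_U\in\{0,-\boldsymbol\gamma\}$, giving $\Theta_2$, or switches it, giving $\Theta_{\rm odd}$. The final value must be $0$. This says exactly that the total number of variables is even.

*Step 3: summation.* Let $Z_+^\infty$ be the product of the large entries over all levels and all $N\ge0$. Let $Z^0_+$ be the corresponding product of small entries. Let $Z^0_-$ be the total contribution of small groups with $N<0$, subject to the cutoff $k_i\ge-C$. The sum over $\pi$ shows that $\ell_{\gamma\gamma'}(F)/d!$ is the part of degree $d$ in $w$ of
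$$Z^\infty_+Z^0_-\sum_{m\ge0}(-1)^m\big(Z^0_+Z^0_--1\big)^m=Z^\infty_+/Z^0_+ .$$
As $d$ is even, we may change the signs of all the $\tilde w_s$. By Lemma 11, the quotient is then the PE of a quadratic polynomial in the $\tilde w_s$. The coefficient of $\tilde w_s\tilde w_{s'}$, for $s<s'$, is
$$\frac{\vartheta}{1-q}-\frac{b\vartheta}{1-bq}=\frac{1-ab}{(1-a)(1-q)(1-bq)}.$$
The coefficient of $\tilde w_s^2$ is
$$\frac{\vartheta_0}{1-q}-\frac{b\vartheta_1+b^2q\vartheta_0}{1-b^2q^2}=\frac{(1-ab)(1+abq)}{(1-a^2)(1-q)(1-b^2q^2)}\qquad(\nu_0=0,2),$$
$$\frac{\vartheta_1}{1-q}-\frac{b\vartheta_0+b^2q\vartheta_1}{1-b^2q^2}=\frac{(1-ab)(a+bq)}{(1-a^2)(1-q)(1-b^2q^2)}\qquad(\nu_0=1).$$
The coefficient of $\tilde w_s$ is $-\frac{1-ab}{\sqrt{ab}\,(1-q)}$ if $\nu_0=2$, and zero otherwise.

These are exactly the coefficients of
$$-K\,\chi_R\Big[-\frac{\sqrt{ab}\,(\tilde w_1+\dots+\tilde w_r)}{(1-a)(1-bq)}\Big],\qquad\text{where}\quad -K=\frac{(1-a)(1-ab)(1-bq)}{ab(1-q)}.$$
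Since $r$ is arbitrary, (6.2) follows. ∎

### 6.3. Proof of Theorem 3

Combine (5.3) and (6.2). After absorbing a common constant into $m_\lambda$ and the factor $q^{-d/2}$ into $y_{1\lambda}$, we obtain
$$G_D^{(d)}=\sum_\lambda m_\lambda y_{0\lambda}^2\,g_\lambda,\qquad G_C^{(d)}=\sum_\lambda m_\lambda y_{0\lambda}y_{1\lambda}\,g_\lambda,\qquad G_B^{(d)}=\sum_\lambda m_\lambda y_{1\lambda}^2\,g_\lambda.$$
The $g_\lambda$ are pairwise orthogonal eigenvectors of $\mathsf H$. So both sides of Theorem 3 equal
$$\sum_\lambda m_\lambda^2\,y_{0\lambda}^2\,y_{1\lambda}^2\,\langle g_\lambda,\mathsf H^ng_\lambda\rangle .$$
Since $a,c,q$ are algebraically independent, the identity holds in $\mathbb Q(t,u,q)$. This proves Theorem 3, and with it Theorems 2 and 1. ∎
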